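\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Almost every AIET of the circle is Morse--Smale]{Almost every affine interval exchange of the circle is Morse--Smale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that almost every affine interval exchange of the circle with prescribed combinatorics and slopes is Morse--Smale, unless all the slopes equal $1$. Likewise, almost every dilation surface with prescribed non-trivial linear holonomy is Morse--Smale in almost every direction. This last conclusion holds for \emph{every} such surface of genus at most two, and for every surface with a dilating singularity. In the remaining cases we reduce it to the existence of one hyperbolic closed geodesic. The proofs combine a recurrence theorem for a splitting induction with the subharmonicity of the Hodge norm.
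\end{abstract}

\maketitle

\section{Introduction.}

Cut the circle $\R/\Z$ into finitely many half-open arcs, stretch each by its own factor, and rearrange them so that they tile the circle again. The resulting map $F$ is an \emph{affine interval exchange transformation} (AIET). Composing it with the rotations $r_t$ gives a family $F_t=F\circ r_t$. When $F$ is replaced by a smooth diffeomorphism, Herman \cite{Herman} proved that a set of parameters of positive measure gives maps without periodic orbits. For AIETs the opposite is expected.

\begin{definition}
An AIET is \emph{Morse--Smale} if it has finitely many periodic orbits, all of multiplier different from $1$, and every other orbit converges to an attracting one. A directional foliation of a dilation surface is \emph{Morse--Smale} if it has no saddle connection and finitely many closed leaves, all hyperbolic, and if every other half-leaf ends at a singular point or spirals onto a closed leaf.
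\end{definition}

Liousse \cite{Liousse} showed that this behaviour is topologically generic among transversely affine foliations. Boulanger, Fougeron and Ghazouani \cite{BFG} proved that $F_t$ is Morse--Smale for almost every $t$ for one map $F$ with four intervals, by means of the Veech group of its suspension, the Disco surface. Call a dilation surface \emph{strict} if its linear holonomy is non-trivial. Ghazouani \cite{Invitation} made two conjectures (see also \cite{FSU} and \cite[Conjecture 4.9]{Schmidhuber}).
\begin{itemize}
\item The Morse--Smale property is generic for the Lebesgue measure on parameter space.
\item On every strict dilation surface, almost every direction is Morse--Smale.
\end{itemize}
Results of this type were known for circle homeomorphisms with two break points \cite{Tori}, for one-holed tori \cite{BG,HW}, and for special surfaces of genus two \cite{BFG,BS}. For general surfaces, one hyperbolic closed geodesic forces the Morse--Smale directions to be dense \cite{Tahar}, and the directions of closed geodesics are always dense \cite{BGT}. Whether a strict surface must have a \emph{hyperbolic} closed geodesic is posed as an open problem in \cite{BGT}.

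Our first theorem proves the first conjecture for the foliations of dilation surfaces, in every genus and for every fixed holonomy.

\begin{theorem}\label{thm:generic}
Take a strict dilation surface glued from triangles, and vary the triangles while keeping the gluing ratios. For Lebesgue-almost every surface so obtained, almost every direction is Morse--Smale.

Likewise, fix the combinatorics and the slopes of an AIET $F$, the slopes being not all $1$. For almost every choice of the lengths of its intervals and of $t$, the map $F_t$ is Morse--Smale.
\end{theorem}

The next one concerns individual surfaces. A singular point is \emph{dilating} if the linear holonomy around it is non-trivial.

\begin{theorem}\label{thm:every}
Let $X$ be a strict dilation surface which has genus at most two or has a dilating singular point. Then almost every direction on $X$ is Morse--Smale.
\end{theorem}

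\begin{corollary}\label{cor:aiet}
Let $F$ be an AIET whose slopes are not all $1$. Suppose that $F$ has at most four intervals, or that $F$ is a homeomorphism (with any number of break points), or that its suspension has a dilating singular point. Then $F_t$ is Morse--Smale for almost every $t$.
\end{corollary}

This contains the almost-everywhere theorem of \cite{BFG} (see Remark \ref{rem:disco}). It also shows that Herman's theorem fails for every piecewise affine circle homeomorphism other than a rotation.

We do not prove the second conjecture in full. For surfaces of genus at least three with no dilating singular point, we only have the almost-everywhere statement of Theorem \ref{thm:generic} and the following reduction to the problem of \cite{BGT}.

\begin{theorem}\label{thm:equiv}
For each $g$, the following are equivalent:
\begin{itemize}
\item on every strict dilation surface of genus $g$, almost every direction is Morse--Smale;
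\item every strict dilation surface of genus $g$ has a hyperbolic closed geodesic.
\end{itemize}
\end{theorem}

\subsection*{Outline of the paper.}
Section \ref{sec:surfaces} sets up the geometry. Sections \ref{sec:induction} and \ref{sec:hodge} contain the two main steps, and Section \ref{sec:global} deduces the theorems.

\subsubsection*{Recurrence.}
We renormalise by flipping edges of a triangulation, as for the veering triangulations of Agol and Gu\'eritaud \cite{Gueritaud}. On any dilation surface, almost every direction is either Morse--Smale or has a Teichm\"uller ray that returns infinitely often to a compact set. For translation surfaces this is due to Kerckhoff, Masur and Smillie \cite{KMS}. From that work and from \cite{MW} we keep the idea that isolated saddle connections are disjoint. Since there is no length or area, the rest of our argument uses only ratios of widths.

\subsubsection*{Exotic surfaces.}
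Call a strict surface \emph{exotic} if it has no hyperbolic closed geodesic. The limit points of a typical recurrent ray are exotic. Here we use the subharmonicity of the Hodge norm, a tool brought to Teichm\"uller dynamics by Forni \cite{Forni}. We then show that an exotic surface has no dilating point and has genus at least three.

\subsubsection*{Varying the surface.}
Widening a flat cylinder of an exotic surface creates a hyperbolic closed leaf. A bounded distortion argument in the style of Kerckhoff \cite{Kerckhoff} turns this into Theorem \ref{thm:generic}.

\section{Dilation surfaces and their triangulations.}\label{sec:surfaces}

\subsection{Dilation surfaces.}
A \emph{dilation surface} $X$ is a closed connected oriented surface obtained from finitely many triangles of the plane by gluing parallel sides with maps $z\mapsto\lambda z+z_0$, $\lambda>0$. The vertices form the singular set $\Sigma$. Up to marking regular points this is the usual definition \cite[\S2]{BGT}. We may mark more points at will, since a direction that is Morse--Smale after marking was so before.

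The logarithm of the linear holonomy is a class $\omega\in H^1(X\setminus\Sigma,\R)$. A point $p\in\Sigma$ has a cone angle $2\pi k_p$, and $\omega$ has a period $\ell_p$ around it. Thus $X$ is strict if $\omega\ne0$, and $p$ is dilating if $\ell_p\ne0$.

Triangulations are always by saddle connections. They all have the same number $N$ of edges, and $N$ bounds the size of any family of pairwise non-crossing saddle connections. There are countably many saddle connections.

A \emph{closed geodesic} is a closed leaf $\gamma$ that avoids $\Sigma$. It is \emph{hyperbolic} if $\omega(\gamma)\neq0$ and \emph{flat} otherwise. Closed geodesics persist, with nearby directions, under small changes of the triangles. Indeed the holonomy of $\gamma$ remains a homothety or a translation, so it preserves a line close to the original one. In the hyperbolic case the lines through the centre of the homothety give closed geodesics in a whole interval of directions, and this also persists.

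We use two published results.

\begin{theorem}[{\cite[Theorem 1.1]{BGT}}]\label{thm:BGT}
On any dilation surface, the directions of closed geodesics are dense.
\end{theorem}

\begin{theorem}[Veech; see \cite{DFG} and {\cite[\S2]{BGT}}]\label{thm:Veech}
A triangulated dilation surface contains no dilation cylinder of angle at least $\pi$, and every affine immersion of an open disc in it extends continuously to the closed disc.
\end{theorem}

The \emph{suspension} of an AIET $F$ with $d$ intervals is the cylinder $\R/\Z\times[0,1]$ with $(x,1)$ glued to $(F(x),0)$. The first return map of its foliation in direction $(t,1)$ is $F_t$. The suspension is strict unless all the slopes are $1$. Its genus $g$ satisfies $d=2g-2+|\Sigma|$, and $g=1$ if $F$ is a homeomorphism. Up to sign, $\ell_p$ is the sum of the jumps of $\log F'$ at the break points lying over $p$.

\subsection{Deformations and limits.}
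The \emph{slope} of a vector $(x,y)$ is $\theta=x/y$. Given a slope $t$, put $x_t=x-ty$. A segment then has a \emph{width} and a \emph{height}, its extents in $x_t$ and in $y$. These depend on the chart, but its \emph{steepness} does not:
\[
\kappa=\frac{\text{height}}{\text{width}}=\frac1{|\theta-t|}.
\]

For $\tau=t+i\eps$ with $\eps>0$, let $X_\tau$ be the surface with charts $(x_t,\eps y)$. Up to a rotation, it is the surface $X^w$ with charts $z_w=z+w\bar z$, where $|w|<1$ and $\tau=i(1-\bar w)/(1+\bar w)$. As Riemann surfaces, the $X^w$ form a holomorphic family.

A triangulation is \emph{$\alpha$-fat} if all its angles are at least $\alpha$. Consider a sequence of surfaces with $\alpha$-fat triangulations and a fixed number of edges. Along a subsequence the gluing pattern is constant and the shapes of the triangles converge. Gluing the limit triangles gives a \emph{limit} $Y$. The natural piecewise affine maps to $Y$ have dilatation tending to $1$, and they carry the classes $\omega$ to a sequence converging to the class of $Y$.

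\subsection{Boxes.}
A \emph{box} is an immersed parallelogram with two horizontal sides and two sides of slope $t$. It is \emph{empty} if its interior contains no singular point. A triangulation is \emph{admissible} for $t$ if each triangle extends to an empty box. The smallest such box is the box of the triangle.

\begin{lemma}\label{lem:exists}
After marking finitely many points, every rotated copy of $X$ has the following property. If $t\in[-2,2]$ and no saddle connection is horizontal or has slope $t$, there is an admissible triangulation for $t$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many open sets modelled on the plane or on a cone. Take $\Sigma$ so dense that every empty box with ratio of height to width in $[1/2,2]$ lies well inside one of them. Fix such a ratio, outside a countable set, so that no empty box with this ratio has four singular points on its boundary. Take all the triangles spanned by three singular points on the boundary of such a box.

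This is the Delaunay triangulation with respect to squares \cite{Gueritaud}. The two facts that make it a triangulation are local and invariant under homotheties. First, triangles from different boxes do not overlap, because the part of the boundary of one box lying outside a homothetic box is connected. Second, each side of a triangle borders another one, found by deforming the box through the two endpoints until it meets a third singular point.
\end{proof}

To prove a statement about almost every direction, we may therefore assume that no saddle connection is horizontal and consider slopes $t\in[-2,2]$ for which admissible triangulations exist. We do so from now on. The letter $C$ denotes a positive constant which may change from line to line.

\section{Generic directions and the splitting induction.}\label{sec:induction}

\subsection{Flips.}
Fix a slope $t$ which is not that of a saddle connection, and an admissible triangulation $\T_0$. Leaves are oriented upwards.

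In each triangle, the width of the widest side is the sum of the widths of the other two. The triangle is \emph{splitting} if this side is at the bottom and \emph{merging} if it is at the top. Since its box is empty, the vertex opposite to the widest side is the highest vertex in the first case and the lowest in the second.

An edge $e$ is \emph{large} if it is the widest side of both adjacent triangles. Their boxes then glue to an empty box, with the endpoints of $e$ on its left and right sides and the two other vertices on its top and bottom sides. The \emph{flip} replaces $e$ by the other diagonal $\sigma$ of the quadrilateral. The new triangulation is admissible. We label the edges and give $\sigma$ the label of $e$. A \emph{splitting sequence} $\T_0,\T_1,\dots$ is obtained by flipping large edges, in any order, for as long as there are any.

\begin{lemma}\label{lem:finite}
If a splitting sequence is finite, the direction is Morse--Smale.
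\end{lemma}

\begin{proof}
In the last triangulation, the triangle above a merging triangle is again merging. A leaf that enters a merging triangle therefore follows a determined path of triangles, which ends in a cycle. The return map of the cycle is an affine contraction of an edge into itself. Its fixed point is not an endpoint, for otherwise the cycle would turn all the way around a vertex without containing a separatrix. So the leaf converges to an attracting closed leaf, or is that leaf.

Symmetrically, each splitting triangle has a unique predecessor, which is splitting. A leaf that stays in splitting triangles for ever must thus stay in one cycle, and it is the repelling closed leaf of that cycle. Backward half-leaves are treated in the same way.
\end{proof}

The leaves through the endpoints of $\sigma$ cut the box of the flip into three strips. Let $b$ be the width of the middle one, and $a\le c$ the widths of the other two. The narrower sides of the old triangles have widths $(a,b+c)$ and $(a+b,c)$. Those of the new triangles have widths $(a,b)$ and $(b,c)$.

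The \emph{imbalance} of a triangle is the absolute value of the logarithm of the ratio of these two widths. We attach to the flip the numbers
\[
m=\log\frac{b+c}{a},\qquad \mu=\log\Big(1+\frac{c}{a+b}\Big),\qquad \delta=\log\Big(1+\frac{2a}{b}\Big),\qquad W=m\mu+\delta^2,
\]
and call $\mu$ its \emph{mass}. They have the following properties.
\begin{itemize}
\item[(F1)] The larger old imbalance is $m$, and the new ones are at most $m+\delta$. If $\beta$ is either old imbalance, then $\log(1+e^{-\beta})\le\mu\le m+\log2$.
\item[(F2)] If $\mu<\log\frac32$, then $c<b$, and both imbalances decrease, by at most $2\mu$.
\item[(F3)] We have $\min(\delta,1)\le4\mu$. Hence $\delta\le4L\mu+\delta^2/L$ for every $L\ge1$.
\item[(F4)] We have $e^{\mu}\kappa(e)\le\kappa(\sigma)\le e^{\delta}\max\kappa(f)$, where $f$ ranges over the sides of the quadrilateral.
\end{itemize}
The first three follow from the formulas; for (F3), separate the cases $a\le b$ and $a\ge b$. For (F4), the height of $\sigma$ is at least that of $e$, and it is the sum of the heights of two sides of widths $a$ and $a+b$.

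\emph{An infinite sequence of flips has infinite total mass.} Otherwise (F2) would eventually apply, the imbalances would stay bounded, and (F1) would bound the masses from below.

\begin{lemma}\label{lem:potential}
A flip changes the sum of the squared imbalances by at most $-\frac14m\mu+4\mu+11\delta^2$.
\end{lemma}

\begin{proof}
Normalise $b=1$. Suppose first that $a\le1$, and put $u=\log(1+c)$, so that $\mu\le u\le\min(2\mu,m)$. One imbalance goes from $m$ to $m-u$, which changes its square by at most $-um\le-m\mu$. The square of the other changes by
\[
\log^2c-\log^2\frac{c}{1+a}\le2\log(1+a)\log^+c\le4\mu .
\]

Suppose now that $a\ge1$. Put $v=\log a\le\delta$ and $u=\log(c/a)\geq 0$. The new squares add up to $v^2+(v+u)^2$, and the old ones to at least $2u^2-2u$. The change is at most
\[
2v^2+2uv-u^2+2u\le6v^2-\tfrac12u^2+4 .
\]
We conclude because $m\mu\le(u+1)^2\le2u^2+2$ and $\delta\ge1$.
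\end{proof}

A \emph{block} is a run of consecutive flips in which every label is flipped.

\begin{lemma}\label{lem:spread}
Mark at least one label. Suppose that marks are never removed, and that a flipped edge gets marked whenever one of the five edges of its quadrilateral is marked. Then all labels are marked after $N$ blocks. The same holds if the flips are performed backwards.
\end{lemma}

\begin{proof}
If some label is unmarked at the start of a block, then some unmarked edge $f$ shares a triangle with a marked one. If another side of that triangle is flipped, it gets marked and still shares a triangle with $f$. So $f$ is marked at the latest when it is flipped.
\end{proof}

\begin{lemma}\label{lem:noclosed}
If every label is flipped infinitely often, there is no closed leaf.
\end{lemma}

\begin{proof}
The numbers of crossings of a closed leaf with the edges obey the same additive relations as the widths. Their sum does not increase, so it is eventually constant. From then on, the leaf misses the sides of widths $a$ and $c$ in each flip, and crosses $\sigma$ as often as $e$. Mark the edges that it crosses. By Lemma \ref{lem:spread} it eventually crosses all edges, a contradiction.
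\end{proof}

\subsection{Flips with large $\delta$ are rare.}
For $n\in\Z$, let $\mathcal S_n$ be the set of saddle connections $\sigma$ with the following property. If $h$ is the height of $\sigma$, the parallelogram $\sigma+[-2^{-n}h,2^{-n}h]\times\{0\}$ is immersed and has no singular point in its interior. This set does not depend on $t$.

\begin{lemma}\label{lem:disjoint}
At most $N$ elements of $\mathcal S_n$ have their slopes in a given interval of length less than $2^{-n}$.
\end{lemma}

\begin{proof}
Suppose that two of them, $\sigma$ and $\sigma'$, cross, and develop from the crossing point. Within the range of heights of $\sigma$, the segment $\sigma'$ stays inside the parallelogram of $\sigma$, so it cannot end there. Hence its range of heights contains that of $\sigma$. By symmetry the two ranges are equal. The upper endpoints are then distinct singular points on the top side of the parallelogram. This gives a horizontal saddle connection, which is excluded.
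\end{proof}

Put $g(u)=\log^2(6/|u|)$ for $|u|\le2$ and $g(u)=0$ otherwise, and let
\[
f_n(t)=\sum_{\sigma\in\mathcal S_n}g\big(2^n(t-\theta(\sigma))\big).
\]

\begin{lemma}\label{lem:lln}
For almost every $t$, all the $f_n(t)$ are finite and $\sum_{n=0}^{n'}f_n(t)=O(n')$.
\end{lemma}

\begin{proof}
Let $E_n$ denote averaging over dyadic intervals of length $2^{-n}$. By Lemma \ref{lem:disjoint}, the supports of the terms of $f_n$ have bounded overlap. So, on $[-2,2]$ and for $0\le n\le n'$,
\[
E_nf_n\le C,\qquad\|f_n\|_2\le C,\qquad\|f_n-E_{n'}f_n\|_2\le C2^{-(n'-n)/4}.
\]
The functions $f_n-E_nf_n$ therefore have exponentially decaying correlations, and the sum of the first $n'$ has variance $O(n')$. Apply Chebyshev's inequality and the Borel--Cantelli lemma along $n'=2^j$, and use $f_n\ge0$ in between.
\end{proof}

From now on $t$ satisfies Lemma \ref{lem:lln}, and constants may depend on $t$ and on the splitting sequence. We give the index $j$ to the quantities attached to the $j$-th flip. Put $S_k=\sum_{j\le k}\mu_j$, and let $K_k$ be the largest steepness of an edge of $\T_k$.

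\begin{proposition}\label{prop:cost}
In an infinite splitting sequence, for all large $k$,
\[
\sum_{j\le k}W_j\le CS_k\qquad\text{and}\qquad C^{-1}S_k\le\log K_k\le CS_k .
\]
\end{proposition}

\begin{proof}
By (F4), the sequence $K_k$ is non-decreasing and
\begin{equation}\label{eq:K}
S_k/N-C\le\log K_k\le C+\sum_{j\le k}\delta_j .
\end{equation}

Consider a flip, the $j$-th, with $a\ge b$, and let $h$ be the height of its new edge $\sigma$. Then $h\le3aK_{j-1}$. Also $h\ge a\,\kappa(e)\ge a/C$, since the steepness of each label increases. Choose $n$ with $2^{-n}\le a/h<2^{1-n}$, so that $-C\le n\le\log_2(6K_{j-1})$. The box of the flip shows that $\sigma\in\mathcal S_n$. Moreover $|t-\theta(\sigma)|=b/h<2^{1-n}$, and
\[
\delta_j^2\le\log^2(3a/b)\le g\big(2^n(t-\theta(\sigma))\big).
\]
A given $\sigma$ is created at most once under each label. By Lemma \ref{lem:lln}, the flips with $a\ge b$ thus contribute at most $C\log K_k$ to $\sum_{j\le k}\delta_j^2$. The other flips have $\delta\le\log3$. With \eqref{eq:K} we get
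\[
\sum_{j\le k}\delta_j^2\le C\sum_{j\le k}\delta_j .
\]

Now (F3) with $L=2C$ shows that both these sums are $O(S_k)$. Summing the inequality of Lemma \ref{lem:potential} gives $\sum_{j\le k}m_j\mu_j=O(S_k)$. The estimate on $K_k$ follows from \eqref{eq:K}.
\end{proof}

\subsection{Windows.}
This subsection is combinatorial. A \emph{configuration} is a finite set of splitting and merging triangles, each with a given ratio between its two narrower sides, in which some top sides are glued to bottom sides. Glued large edges with $b>0$ can be flipped, and (F1) and (F2) still hold. Unglued sides are never flipped.

A finite or infinite sequence of flips is \emph{$\Lambda$-regular} if $\sum_{j\le k}W_j\le\Lambda\sum_{j\le k}\mu_j$ for every $k$. We produce such sequences by the usual Pliss argument. For any sequence of flips put
\[
P_k=\sum_{j\le k}(W_j-\Lambda\mu_j).
\]
If $k$ maximises $P$ over an interval of times, the flips that follow $k$ in this interval form a $\Lambda$-regular sequence. In particular, an infinite $\Lambda$-regular sequence has arbitrarily late tails that are $(\Lambda+1)$-regular.

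\begin{lemma}\label{lem:compact}
Consider $\Lambda$-regular sequences, indexed by $\nu$, whose total masses tend to infinity. Suppose that the initial configurations have the same gluing pattern and that their ratios converge in $[0,\infty]$. Let $U$ be the union of the triangles whose imbalance tends to infinity. Along a subsequence, the flips that do not take place inside $U$ converge, one after the other, to an infinite $\Lambda$-regular sequence on the limit of the complement of $U$.
\end{lemma}

\begin{proof}
Call a flip \emph{inner} if both its triangles lie in $U$, and \emph{outer} otherwise. Suppose that the first $k\ge0$ outer flips avoid $U$ and converge. Let $S$ bound their total mass, and let $M_\nu\to\infty$ be the least initial imbalance in $U$.

We claim that the total mass $I$ of the inner flips preceding the next outer flip tends to $0$. By (F2), each inner flip has $m\ge M_\nu-1$, up to and including the first one that brings their total mass above $1/10$. Up to that point regularity gives $(M_\nu-1)I\le\Lambda(S+I)$. So the threshold is never reached for large $\nu$, and $I\to0$. In particular the imbalances in $U$ still tend to infinity, and there is a next outer flip.

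This flip involves a triangle of bounded imbalance, so its mass is bounded below by (F1). Regularity gives $m\mu+\delta^2\le\Lambda(S+1+\mu)$. Hence $m$ is bounded, and then so are $\mu$ and $\delta$. The flip therefore avoids $U$ and creates triangles of bounded imbalance, and we can make it converge. We conclude by induction and a diagonal extraction. The limit is $\Lambda$-regular because inner flips have $W\ge0$ and mass tending to $0$.
\end{proof}

\begin{lemma}\label{lem:boundary}
If every component of a configuration has an unglued side, the configuration has no infinite regular sequence.
\end{lemma}

\begin{proof}
Take a counterexample with the fewest triangles, for any value of $\Lambda$, and an unglued side $f$. Consider the width of the triangle adjacent to $f$, in units of the width of $f$. It is at least $1$ and does not increase, so it converges.

Apply Lemma \ref{lem:compact} to later and later regular tails. If $U$ is not empty, the limit is a smaller counterexample. If $U$ is empty, the triangle adjacent to $f$ takes part in no flip of the limit sequence. Indeed, such a flip would reduce the width above by a definite factor at arbitrarily late times. Removing this triangle again gives a smaller counterexample.
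\end{proof}

An \emph{$M$-window} is a run of at most $M$ flips, made of $N$ blocks, during which all imbalances are at most $M$.

\begin{lemma}\label{lem:window}
For every $\Lambda$ there is $M$ with the following property. On a connected configuration with $N$ edges and no unglued side, every $\Lambda$-regular sequence of total mass at least $M$ begins with an $M$-window.
\end{lemma}

\begin{proof}
Otherwise, apply Lemma \ref{lem:compact} to counterexamples with $M\to\infty$. By Lemma \ref{lem:boundary}, $U$ is empty. In the limit sequence every label is flipped infinitely often: if not, we could take a late regular tail, unglue an edge that it never flips, and contradict Lemma \ref{lem:boundary}. So the limit begins with $N$ blocks. The approximating sequences then begin with windows for a fixed $M$, a contradiction.
\end{proof}

\subsection{Recurrence.}

\begin{proposition}\label{prop:rec}
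For almost every $t$, every infinite splitting sequence has the following properties.
\begin{itemize}
\item[(a)] There are $M,\alpha>0$ and disjoint $M$-windows ending at times $k_1<k_2<\cdots$ such that, with $\eps_n=1/K_{k_n}$, the triangulation $\T_{k_n}$ is $\alpha$-fat on $X_{t+i\eps_n}$. Moreover $\eps_n\to0$ and $\log(1/\eps_n)\le Cn$.
\item[(b)] Fix a point lying on none of the edges, or the germ of a separatrix. In a fixed chart there, the triangle of $\T_{k_n}$ that contains it has width at most $Ce^{-n/C}$.
\item[(c)] For every $\eta>0$ there is $\alpha'>0$ such that, for all small $\eps$, some $X_{t+i\eps'}$ with $\eps^{1+\eta}\le\eps'\le\eps$ has an $\alpha'$-fat triangulation.
\end{itemize}
\end{proposition}

\begin{proof}
We first show that an $M$-window ending at time $k$ makes $\T_k$ fat on $X_{t+i/K_k}$, with an angle depending only on $M$. In each flip of the window the six edges involved have comparable widths, and $\sigma$ has the largest height. So $\kappa(\sigma)\ge C^{-1}\kappa(f)$ for each of the five old edges $f$. Let $K$ be the largest steepness at the start, and after $j$ flips mark the edges of steepness at least $C^{-j}K$. By Lemma \ref{lem:spread} and (F4), all edges of $\T_k$ have steepness comparable to $K_k$. In the coordinates $(x_t,y/K_k)$, the three widths and the three heights of the sides of a triangle are therefore all comparable. The vertex opposite to the widest side is the highest or the lowest, so the triangle is fat.

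(a) Take $\Lambda$ so large that $P_k\le-S_k$ for large $k$, as Proposition \ref{prop:cost} allows. Put $k_0=0$. Given $k_{n-1}$, a time maximising $P$ over $[k_{n-1},\infty)$ starts an $M$-window by Lemma \ref{lem:window}. Let $k_n$ be its end. During a window $P$ decreases by a bounded amount, so $P_{k_n}\ge-Cn$. Hence $S_{k_n}\le Cn$ and $\log K_{k_n}\le Cn$.

(b) This width never increases. In each window the triangle takes part in a flip, which divides its width by at least $1+e^{-M}$.

(c) Put $s=\log(1/\eps)$. By Proposition \ref{prop:cost}, $\delta_k^2=O(\log K_k)$. So the times at which $s\le\log K_k\le(1+\eta)s$ form an interval $[k',k'']$ over which $\sum\delta_j\ge\eta s/2$ and $\sum W_j\le Cs$. By (F3) with $L=4C/\eta$, the mass of this interval is at least $C^{-1}\eta^2s$. Hence $P_{k'}-P_{k''}\ge s$ for some $\Lambda$ that does not depend on $s$. A time maximising $P$ over $[k',k'']$ then starts a $\Lambda$-regular sequence, within this interval, of mass at least $s/\Lambda$. For large $s$, Lemma \ref{lem:window} applies to it.
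\end{proof}

By Lemma \ref{lem:finite}, these conclusions hold for almost every direction that is not Morse--Smale.

\section{The Hodge norm of the holonomy.}\label{sec:hodge}

The \emph{energy} of a real $1$-form $\varphi$ on a Riemann surface is $\int\varphi\wedge*\varphi$. The energy of a cohomology class is the least energy of its closed representatives, that is, its squared Hodge norm.

\begin{lemma}\label{lem:hodge}
In a holomorphic family of closed Riemann surfaces over a disc, the energy of a fixed non-zero real class is subharmonic. Its inverse is bounded above by a positive harmonic function.
\end{lemma}

\begin{proof}
Choose a symplectic basis of real homology in which the class has period $1$ on the first $B$-cycle and $0$ on all other cycles. The period matrix $\Pi$ is holomorphic, and the energy equals
\[
\big((\im\Pi)^{-1}\big)_{11}=\max_v\big(2v_1-v^{T}(\im\Pi)\,v\big)\ge\frac{1}{\im\Pi_{11}} .\qedhere
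\]
\end{proof}

\subsection{Limits are exotic.}

\begin{proposition}\label{prop:limit}
Let $X$ be strict. For almost every $t$ and every infinite splitting sequence, all limits $Y$ of the surfaces $X_{t+i\eps_n}$ of Proposition \ref{prop:rec} are exotic. They have the same genus and the same numbers $\ell_p$ as $X$.
\end{proposition}

\begin{proof}
The last assertion is clear, and it shows that $Y$ is strict if some $\ell_p$ is non-zero. Otherwise $\omega$ is a non-zero class on the closed surface. By Lemma \ref{lem:hodge} and Fatou's theorem, for almost every $t$ its energy on $X_{t+i\eps}$ stays bounded below as $\eps\to0$. So the holonomy class of $Y$ has positive energy, and $Y$ is strict.

Let $Z$ be the closed set of slopes in which $X$ has no hyperbolic closed geodesic. By Lemma \ref{lem:noclosed} we have $t\in Z$, and we may assume that $t$ is a density point of $Z$. Suppose that $Y$ has a hyperbolic closed geodesic. Then there is a bounded interval $I$ such that, for infinitely many $n$, the surface $X_{t+i\eps_n}$ has hyperbolic closed geodesics of all slopes in $I$. This means that $t+\eps_nI$ is disjoint from $Z$, a contradiction.
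\end{proof}

An exotic surface has no Morse--Smale direction. So Propositions \ref{prop:rec} and \ref{prop:limit} apply to almost all its directions.

\subsection{Dilating singular points.}

\begin{proposition}\label{prop:residue}
An exotic surface $Y$ has no dilating singular point.
\end{proposition}

\begin{proof}
We measure the size of $Y^w$ near each singular point and use it to bound the energy of $\omega$. The bound will violate the mean value inequality. Let $d$ be the hyperbolic distance in the disc $|w|<1$.

\smallskip
\emph{Step 1: local scales.} At each $p\in\Sigma$, fix a chart $z$ centred at $p$ on a sector of angle $2\pi k_p$. For each ray of the sector, consider the discs of $Y^w$ that are centred on this ray, have $p$ on their boundary and contain no singular point. Let $R$ be the supremum of their radii in the chart $z_w$. Let $\rho_p^-(w)$ and $\rho_p^+(w)$ be the infimum and the supremum of $R$ over the rays, and put
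\[
U(w)=\sum_p\log\big(\rho_p^+(w)/\rho_p^-(w)\big).
\]

If $Y^w$ has an $\alpha$-fat triangulation, both $\rho_p^\pm$ are comparable to the lengths of the edges at $p$. Indeed, a small disc lies in the triangles around $p$. Conversely, some edge at $p$ makes an angle at most $\pi/2-\alpha$ with the given ray, and its endpoint is not in the disc. So $U(w)\le C(\alpha)$.

The linear map from $z_w$ to $z_{w'}$ and its inverse have norm at most $e^{d(w,w')}$. It sends a disc of radius $R$ through $p$ to an ellipse that contains a disc of radius $e^{-3d(w,w')}R$ tangent to it at $p$. Hence
\begin{equation}\label{eq:lip}
\big|\log\rho_p^\pm(w)-\log\rho_p^\pm(w')\big|\le3d(w,w')+C .
\end{equation}

Let $w$ tend to the boundary along a radius, and put $s=d(0,w)$. The radius stays at bounded distance from a ray $\{t+i\eps\}$, with $s=\log(1/\eps)+O(1)$. We claim that for almost every radius
\begin{equation}\label{eq:radial}
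U(w)=o(s)\qquad\text{and}\qquad\limsup\frac{\log\rho_p^-(w)}{s}<0\quad\text{for all }p .
\end{equation}
The first statement follows from \eqref{eq:lip} and Proposition \ref{prop:rec}(c). For the second, take the last $n$ with $\eps_n\ge\eps$, so that $n\ge s/C$ by (a). By (b), $\T_{k_n}$ has an edge at $p$ of width at most $Ce^{-n/C}$. Its length in $Y_{t+i\eps}$ is at most twice its width, and this bounds $\rho_p^-$.

\smallskip
\emph{Step 2: a representative of $\omega$.} Let $r$ be the radius of the largest disc without singular points centred at a given point of $Y^w$. It is $1$-Lipschitz in charts. The form $d\log r$ is globally defined, and we choose signs so that it represents $\omega$. By Theorem \ref{thm:Veech}, this largest disc has a singular point on its boundary. So the initial segments of length $R$ of the rays of Step 1 are disjoint and cover $Y^w$ up to a null set. On them $r=|z_w|$.

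Define a conformal coordinate $\zeta$ at $p$, depending holomorphically on $w$, by $\log z_w=(k_p-i\ell_p/2\pi)\log\zeta$. Then
\[
d\log|z_w|=k_p\,d\log|\zeta|+\frac{\ell_p}{2\pi}\,d\arg\zeta .
\]
On the sector, $\log|\zeta|=c_p\log|z_w|+O(1)$ for a constant $c_p>0$. Put $q_p(w)=C^{-1}\rho_p^-(w)^{c_p}$, with $C$ so large that the disc $B_p=\{|\zeta|<q_p(w)\}$ lies in $\{|z_w|<\rho_p^-\}$. The $B_p$ are embedded and disjoint, and their radii in $z_w$ are comparable to $\rho_p^-$. In polar coordinates, the energy of $d\log r$ outside the $B_p$ is at most
\[
\int \frac{d\,\mathrm{area}}{r^2}\le C\big(1+U(w)\big).
\]
Inside $B_p$ we replace $d\log r$ by $\frac{\ell_p}{2\pi}\,d\arg\zeta$. The two forms agree along $\partial B_p$, so the result is a closed form $\varphi_w$ representing $\omega$.

\smallskip
\emph{Step 3: the mean value inequality.} Fix $w_0\in(0,1)$ and take $q>0$ very small. For $|w|\le w_0$, remove the discs $\{|\zeta|<q\}$ from $Y^w$. Glue in a fixed sphere with $|\Sigma|$ holes, using the coordinates $\zeta/q$ along the boundary circles. This gives a holomorphic family of closed Riemann surfaces. Since $\sum\ell_p=0$, a fixed closed form on the holed sphere extends $\varphi_w$ to the closed surface. Let $\mathcal E(w)$ be the energy of the class defined by $\varphi_0$.

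The class of $\varphi_w$ differs from that of $\varphi_0$ by a combination of the Poincar\'e duals of the gluing circles. The coefficients are bounded for $|w|\le w_0$ and do not depend on $q$. We correct the difference by adding multiples of $d\log|\zeta|$ on the annuli $\{q<|\zeta|<q_p(w)\}$. The extra energy is $O(1/\log(1/q))$. Thus, as $q\to0$,
\[
\mathcal E(w)\le\sum_p\frac{\ell_p^2}{2\pi}\log\frac{q_p(w)}{q}+C\big(1+U(w)\big)+o(1),
\]
with $C$ independent of $w_0$. On the other hand, the periods around the annuli force
\[
\mathcal E(0)\ge\sum_p\frac{\ell_p^2}{2\pi}\log\frac{q_p(0)}{q}.
\]
The function $\mathcal E$ is subharmonic by Lemma \ref{lem:hodge}. In the mean value inequality the terms in $\log q$ cancel. Letting $q\to0$, we find that the average of
\[
\sum_pc_p\,\ell_p^2\log\rho_p^-(w)+C\,U(w)
\]
over the circle $|w|=w_0$ is bounded below, independently of $w_0$.

Divide by $s=d(0,w_0)$ and let $w_0\to1$. The quotient is uniformly bounded by \eqref{eq:lip}. If some $\ell_p$ is non-zero, its upper limit is negative along almost every radius, by \eqref{eq:radial}. This contradicts Fatou's lemma.
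\end{proof}

\subsection{Genus one and two.}

\begin{proposition}\label{prop:genus}
An exotic surface $Y$ has genus at least three.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:residue}, $\omega$ is a non-zero class in $H^1(Y,\R)$. Orient the non-horizontal closed geodesics upwards and identify them with their Poincar\'e duals. They are flat, so they lie in the symplectic orthogonal $\omega^\perp$. All crossings of two of them have the same sign, which is given by the order of their slopes.

For almost every $t$, pass to a subsequence along which $Y_{t+i\eps_n}$ converges to an exotic surface $Y'$. By Theorem \ref{thm:BGT}, $Y'$ has closed geodesics of infinitely many slopes. Isotopic flat closed geodesics are parallel, and disjoint closed curves fall into finitely many isotopy classes. So two non-horizontal ones cross. By persistence we get closed geodesics $\gamma_n,\gamma_n'$ of $Y$ such that:
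\begin{itemize}
\item their intersection number is a non-zero integer;
\item their slopes lie in the interval $I_n(t)=[t-C\eps_n,t+C\eps_n]$;
\item their classes have bounded energy on $Y_{t+i\eps_n}$.
\end{itemize}
In genus one $\omega^\perp$ is a line, which contradicts the first point. Suppose that the genus is two. Then $H=\omega^\perp/\R\omega$ is a symplectic plane. Fix a compatible Euclidean norm on it.

\smallskip
\emph{Step 1: some of these geodesics are long.} The classes $\gamma_n,\gamma_n'$ span an open cone in $H$ of angle at least $1/(|\gamma_n||\gamma_n'|)$. If two intervals $I_n(t)$ and $I_{n'}(t')$ are disjoint, the four intersection numbers between the two pairs have the same weak sign, and they are not all zero. So the two cones are disjoint.

The angles attached to disjoint intervals therefore add up to at most $2\pi$. By Vitali's covering lemma, the set of $t$ for which the ratio of the angle to $|I_n(t)|$ tends to infinity is null. We fix $t$ outside this set. After extracting, and exchanging $\gamma_n$ and $\gamma'_n$ if needed, we have $|\gamma_n|^2\ge1/(C\eps_n)$, and $v_n=\gamma_n/|\gamma_n|$ converges to a unit vector $v$.

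\smallskip
\emph{Step 2: the limit has trivial holonomy.} For $u\in H$, let $Q_u(\eps)$ be $1/\eps$ times the least energy on $Y_{t+i\eps}$ of a class of $\omega^\perp$ projecting to $u$. Writing closed forms as $\varphi=\varphi_1\,dx_t+\varphi_2\,dy$, we have
\[
Q_u(\eps)=\min_\varphi\int\big(\varphi_1^2+\eps^{-2}\varphi_2^2\big)\,dx\,dy .
\]
This is a non-increasing function of $\eps$. By Step 1, $Q_{v_n}(\eps_n)\le C$. So $Q_{v_n}(\eps)\le C$ for $\eps\ge\eps_n$, and in the limit $Q_v(\eps)\le C$ for all $\eps$. Hence $Q_v(\eps)$ has a finite positive limit as $\eps\to0$.

The minimiser for $Q_v(\eps_n)$ is a harmonic form on $Y_{t+i\eps_n}$. Using it as a competitor at $2\eps_n$ gives
\[
\frac34\int\eps_n^{-2}\varphi_2^2\,dx\,dy\le Q_v(\eps_n)-Q_v(2\eps_n)\longrightarrow0 .
\]
Normalise these forms to have energy $1$. Along a subsequence they converge to a non-zero harmonic form on $Y'$ of the shape $\psi\,dx$. Such a form is closed and co-closed only if $\psi$ is locally constant. Rescaling the charts so that $|\psi|=1$ makes all transition maps translations. This contradicts the strictness of $Y'$.
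\end{proof}

\section{The global picture.}\label{sec:global}

\subsection{Individual surfaces.}

\begin{proof}[Proof of Theorems \ref{thm:every} and \ref{thm:equiv} and of Corollary \ref{cor:aiet}]
Suppose that $X$ is strict and that its directions which are not Morse--Smale have positive measure. By Lemma \ref{lem:finite} and Proposition \ref{prop:limit}, there is an exotic surface with the same genus and the same numbers $\ell_p$. This gives one implication of Theorem \ref{thm:equiv}; the other is immediate. By Propositions \ref{prop:residue} and \ref{prop:genus}, $X$ has no dilating point and has genus at least three. This is Theorem \ref{thm:every}.

The corollary follows by suspension, since $d\le4$ implies $g\le2$, and a homeomorphism has $g=1$.
\end{proof}

\begin{remark}\label{rem:disco}
For the Disco surface, \cite{BFG} obtains exactly one attracting and one repelling closed leaf. This follows from the Morse--Smale property. Two isotopic closed leaves would bound a cylinder of angle at least $\pi$, which Theorem \ref{thm:Veech} excludes. So there are at most three closed leaves. The symmetry $-\mathrm{Id}$ of that surface exchanges the attracting and the repelling ones.
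\end{remark}

\subsection{Varying the widths.}
Let $\T$ be a triangulation of a surface, with no vertical edge, and take $t=0$. We multiply the width of each edge $e$ by a number $\xi_e$. The new widths are consistent if, in each triangle with widest side $e$ and other sides $f,f'$,
\begin{equation}\label{eq:switch}
\xi_e=\lambda\,\xi_f+(1-\lambda)\,\xi_{f'},\qquad\lambda=\frac{\text{width of }f}{\text{width of }e}.
\end{equation}
Let $\Cone(\T)$ be the cone of positive solutions. Each of its points defines a transversely affine foliation.

On a strict surface the equations \eqref{eq:switch} are independent. Indeed, a linear relation between them would rescale the triangles so that all gluings are translations. The solution space therefore varies continuously with the strict surface.

\begin{lemma}\label{lem:twist}
If $Y$ is exotic, some $\xi\in\Cone(\T)$ defines a foliation with a hyperbolic closed leaf.
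\end{lemma}

\begin{proof}
Let $J$ be an interval around $0$ containing no slope of an edge of $\T$. Mark enough points to apply Section \ref{sec:induction}. By Theorem \ref{thm:BGT} there is a closed geodesic $\gamma$, necessarily flat, with slope $t_0\in J$. Choose $t\in J\setminus\{t_0\}$ to which Proposition \ref{prop:rec} applies.

Every segment transverse to the slope $t$ meets an incoming separatrix. To see this, take a point slightly above the segment. By Proposition \ref{prop:rec}(b), it lies in arbitrarily narrow boxes of triangles, and each has a singular point on its top side.

Follow each incoming separatrix backwards until it first meets $\gamma$, if it does. This cuts $\gamma$ into finitely many intervals. By the previous paragraph, each of them returns to $\gamma$, and it does so in one piece. Suppose that all the branches of this return map are isometries. Then it is onto, and its flow boxes cover $Y$ because there is no saddle connection of slope $t$. The length on $\gamma$ then extends along the leaves to a translation structure on $Y$, which is impossible. So some branch has derivative different from $1$.

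Now cut along $\gamma$ and insert a flat cylinder of horizontal width $u\geq0$. This composes the return map with a rotation of angle proportional to $u$. For a suitable $u$, the branch found above has an interior fixed point, which gives a hyperbolic closed leaf. As $t_0$ and $t$ both lie in $J$, the curve $\gamma$ crosses each edge of $\T$ in the same sense as the leaves of slope $t$. So the insertion only adds $u$ to the width of an edge at each crossing, in the chart along $\gamma$. The new foliation is therefore defined by a point of $\Cone(\T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
The horizontal components $x$ of the sides of the triangles satisfy linear equations given by the gluing ratios, and the vertical components $y$ satisfy the same equations. The surfaces under consideration thus form an open set of pairs $(x,y)\in V\times V$, for a vector space $V$. Rotations preserve the Lebesgue measure on it. By Fubini's theorem, it is enough to show that the vertical foliation of almost every such surface is Morse--Smale.

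We may work near a surface with no horizontal or vertical saddle connection. Mark points and choose an admissible triangulation $\T_0$. Marking adds free coordinates, and a change of triangulation is a linear change of coordinates. The triangulation $\T_0$ stays admissible nearby, because the boundary of the box of a triangle contains no singular point besides its vertices.

Fix a combinatorial rule for choosing the next large edge. The splitting sequence then depends only on $x$, which lies in the cone $\Cone_0\subset V$ of positive widths. Let $\Cone_k(x)$ be the subcone of vectors having the same first $k$ flips as $x$. It is identified with $\Cone(\T_k)$, the point $x$ corresponding to $\xi=(1,\dots,1)$. Write $|x'|$ for the sum of the widths of the edges of $\T_0$ in fixed charts, and measure subcones by the volume of their part in $\{|x'|\le1\}$.

Let $\mathcal B$ be the set of $x$ for which every label is flipped infinitely often. It is determined by the cones $\Cone_k(x)$. By the martingale convergence theorem, the density of $\mathcal B$ in $\Cone_k(x)$ tends to $1$ for all $x\in\mathcal B$ outside a null set $\mathcal B_0$.

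We claim that $x\in\mathcal B_0$ whenever the vertical direction of $(x,y)$ satisfies the conclusions of Propositions \ref{prop:rec} and \ref{prop:limit}. Clearly $x\in\mathcal B$. Let $x'\in\Cone_{k_n}(x)$ have coordinates $\xi$ in $\Cone(\T_{k_n})$, and undo the flips of the $n$-th window. The restored edge of each flip is wider than the five others, and for $x$ all six widths are comparable. Lemma \ref{lem:spread}, used backwards, shows that all the coordinates of $x'$ at the start of the window are at least $C^{-1}\max\xi$. They are also at most $\max\xi$, and $|x'|/|x|$ is a convex combination of them. Hence
\begin{equation}\label{eq:distortion}
C^{-1}\max\xi\le|x'|/|x|\le\max\xi .
\end{equation}

Pass to a subsequence along which the rescaled surfaces converge to an exotic surface $Y$, with limit triangulation $\T$. All edges of $\T_{k_n}$ have steepness comparable to $1/\eps_n$, so $\T$ has no vertical edge. Lemma \ref{lem:twist} gives a point of $\Cone(\T)$ with a hyperbolic closed leaf. Such a leaf survives small changes of $\xi$ and of the ratios $\lambda$, and the solution space of \eqref{eq:switch} varies continuously. So for large $n$, the part of $\Cone(\T_{k_n})$ where $\max\xi\le1$ contains a ball of fixed radius whose points all have a closed leaf. By Lemma \ref{lem:noclosed} these points are not in $\mathcal B$. By \eqref{eq:distortion}, the density of $\mathcal B$ in $\Cone_{k_n}(x)$ stays away from $1$. This proves the claim.

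The direction of slope $t$ on $(x,y)$ is the vertical direction of $(x-ty,y)$. So for almost every $(x,y)$ and almost every small $t$, either this direction is Morse--Smale or $x-ty\in\mathcal B_0$. Since $\mathcal B_0$ is null, Fubini's theorem gives the first assertion.

For the second, apply this to the suspension of $F$, sheared so that the slope $t$ becomes vertical. The vertical foliation depends only on $x$, so almost every $x$ near that of the sheared suspension gives a Morse--Smale foliation. Up to scaling, such an $x$ amounts to the lengths of the intervals and the twist $t$ of the cylinder, and the return map of its foliation is the corresponding $F_t$.
\end{proof}

\end{document}
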